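\documentclass{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\renewcommand{\O}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\uu}{\mathfrak u}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Aut}{\operatorname{Aut}}
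\newcommand{\End}{\operatorname{End}}
\newcommand{\Frac}{\operatorname{Frac}}

\begin{document}
\title[Open monodromy orbits for $p$-adic families of curves]{Open monodromy orbits on non-abelian cohomology\\ for $p$-adic families of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\begin{abstract}
We prove a non-abelian big monodromy theorem for every non-isotrivial family of smooth proper curves over a rigid space over a $p$-adic field. The geometric fundamental group of the base has open orbits on the $p$-adic $\SL_n$-character variety of a fibre and on all its powers, provided $(g,n)\neq(2,2)$. The base may be an arbitrarily small disc. The main ingredient is an irreducibility theorem for the mixed Hodge structure on the completed local ring of the character variety, which holds for every complex curve. We transfer it to the $p$-adic setting by relative $p$-adic Hodge theory and the Ax--Schanuel theorem.
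\end{abstract}

\subsection{Big monodromy for non-abelian cohomology}
Let $K$ be a finite extension of $\Q_p$ and let $C$ be its completed algebraic closure. Let $f:X\to S$ be a smooth proper family of geometrically connected curves of genus $g\geq 2$ over a smooth geometrically connected rigid space over $K$. The relative Hodge--Tate sequence \cite[\S6]{Heu} reads
\begin{equation}\label{eq:HT}
0\to R^1f_\ast\O\otimes\wh\O_S\to R^1f_\ast\wh\Z_p\otimes\wh\O_S\to f_\ast\Omega_{X|S}(-1)\otimes\wh\O_S\to 0.
\end{equation}
The Kodaira--Spencer map obstructs a splitting of this sequence. A variation of the curves therefore forces the local system $R^1f_\ast\Z_p$ to have monodromy, even when $S$ is a disc. This monodromy can be small: on a small disc around a curve with ordinary reduction, it is unipotent.

In this article we show that the monodromy on \emph{non-abelian} cohomology is always big. Let $\wh\Pi$ be the fundamental group of a geometric fibre of $f$. It carries an outer action of $\pi_1(S_C)$. For a finite extension $E$ of $\Q_p$, let $\mathcal M_n(E)$ be the set of isomorphism classes of continuous absolutely irreducible representations $\wh\Pi\to\SL_n(E)$. This is an $E$-analytic manifold of dimension $(2g-2)(n^2-1)$, open in the $E$-points of the character variety $M_n$ of the surface group. We call a rank $n$ \emph{admissible} if $n\geq 2$ and $(g,n)\neq(2,2)$.

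\begin{Theorem}\label{t:main}
Assume that $f$ is not isotrivial. Let $n_1,\dots,n_m$ be admissible ranks and let $\rho_i\in\mathcal M_{n_i}(E)$ be representations with finite image.
\begin{enumerate}
\item The point $(\rho_1,\dots,\rho_m)$ has an open neighbourhood $V\cong\Z_p^e$ in $\prod_i\mathcal M_{n_i}(E)$ with the following property. There is a non-zero $\Delta\in\Q_p\langle u_1,\dots,u_e\rangle$ such that the $\pi_1(S_C)$-orbit of every $v\in V$ with $\Delta(v)\neq0$ is open in $\prod_i\mathcal M_{n_i}(E)$.
\item If $p$ divides neither the $n_i$ nor the orders of the images of the $\rho_i$, one can take for $V$ the entire residue disc, that is, all tuples with the same residual representations.
\end{enumerate}
\end{Theorem}

There is no condition on $p$, on the reduction of the curves, or on the size of $S$. The $\rho_i$ need not be distinct. Such representations exist in every rank once $E$ is large enough: the clock and shift matrices, scaled to have determinant one, generate a finite irreducible group, and $\wh\Pi$ surjects onto it. Since $m$ is arbitrary, the action is far from factoring through a $p$-adic Lie group, in contrast to \eqref{eq:HT}.

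Applied to algebraic families, the theorem gives the following.

\begin{Corollary}\label{c:complex}
Let $\Gamma$ be the monodromy group of a non-isotrivial algebraic family of smooth proper complex curves of genus $g\geq2$ over a smooth connected base. Let $n_1,\dots,n_m$ be admissible. Then for every prime $p$ and every large enough finite extension $E$ of $\Q_p$, some $\Gamma$-orbit in $\prod_i\mathcal M_{n_i}(E)$ has open closure. In particular, $\Gamma$ has Zariski dense orbits on $\prod_iM_{n_i}$.
\end{Corollary}

We make no claim about residue discs that contain no irreducible representation with finite image, or about families that are only defined over $C$.

\subsection{Previous results on non-abelian monodromy}
The closest earlier results that we know concern algebraic families with additional hypotheses.
\begin{enumerate}
\item Katzarkov--Pantev--Simpson \cite{KPS} find Zariski dense orbits in odd rank for families of large genus with at least hyperelliptic monodromy, and for certain Lefschetz pencils of high degree. They conjecture Zariski density for arbitrary non-isotrivial families; see \cite[Conjecture 1.3]{Ban}. For $\SL_n$ with $n$ admissible, this is the last sentence of Corollary~\ref{c:complex}.
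\item Banerjee \cite{Ban} proves Zariski density and ergodicity statements for Lefschetz pencils.
\item Golsefidy--Tamam \cite{GT} prove $p$-adic openness results for orbit closures of pure mapping class groups in rank two. Cantat--Jang \cite{CJ} study $p$-adic orbit closures on affine surfaces.
\end{enumerate}
In Theorem~\ref{t:main} the group is the fundamental group of a $p$-adic disc, where no Dehn twists are available. Moreover, openness does not follow from Zariski density, since it also excludes analytic first integrals.

We take from \cite{KPS} the idea of localising at an irreducible representation with finite image. There one finds an open orbit in the tangent space. In our setting no such orbit need exist, and we use the entire completed local ring. The comparison of $p$-adic and complex period maps along a common formal curve follows Lawrence--Venkatesh \cite{LV}.

\subsection{Irreducibility of the formal tangent sheaf}
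The completed local ring $R$ of $M_n$ at such a point carries a mixed Hodge structure, as in the work of Hain and Eyssidieux--Simpson \cite{Hai,ES}. Its Hodge filtration is the filtration by degree along the fibres of the map which forgets the connection of a flat bundle; compare \cite{Sim}. Call a formal vector field \emph{$F$-finite} if it is polynomial along these fibres, and \emph{$\ol F$-finite} if the same holds for the conjugate curve. Our main technical result is the following.

\begin{Theorem}[Theorem~\ref{t:irred}]\label{t:irred-intro}
Let $n$ be admissible. A non-zero $\Frac(R)$-space of formal vector fields which is spanned by $F$-finite fields, and also by $\ol F$-finite fields, contains all formal vector fields.
\end{Theorem}

The two finiteness conditions together force such a space to converge, and then to define an algebraic distribution on the de Rham moduli space. We rule this out by degenerating to the Hitchin fibration. The last step is a relative of the theorem that de Rham moduli spaces have no non-constant regular functions \cite{BR}.

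\subsection{From complex to $p$-adic monodromy}
Let $\g$ be the Lie algebra of the monodromy on $R$ over the Zariski closure of $S$ in the moduli space of curves. Theorem~\ref{t:irred-intro} shows that every sufficiently deep part of $\g$ of negative Hodge degree is generically transitive (\S\ref{s:hodge}). On the $p$-adic side, the Kodaira--Spencer field of $R$, which is the non-linear analogue of the obstruction to splitting \eqref{eq:HT}, lies in the graded Lie algebra of the monodromy over $S_C$. By Ax--Schanuel, this Lie algebra then accounts for all but a finite-dimensional part of $\g/F^0$. This is enough to produce open orbits (\S\ref{s:padic}).

\section{Setup and Recollections}\label{s:setup}
Let $X$ be a smooth proper complex curve of genus $g$ and let $n$ be admissible. We use the following facts.
\begin{enumerate}
\item[(M1)] The moduli space $N$ of stable bundles of rank $n$ with trivial determinant is smooth, unirational and simply connected, of dimension $d=(g-1)(n^2-1)$. Its Picard group is generated by an ample bundle $L$, and $c_1(L)\neq0$ in $H^2(N,\Q)$. It is open in a normal projective variety with complement of codimension $\geq2$, so its meromorphic functions are rational \cite{DN,DU}.
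\item[(M2)] The moduli space $\mathfrak M$ of stable $\lambda$-connections for $\SL_n$ is smooth over $\mathbb A^1$ and has a $\mathbb G_m$-action scaling $\lambda$ \cite{Sim}. Let $\mathfrak M^\circ$ be the locus where the underlying bundle is stable. Its fibre over $1$ is an affine bundle $q:M^\circ\to N$, analytically open in $M_n$. Its fibre over $0$ is $T^\ast N$. If $g_{jk}$ are transition functions of $L$, then $\mathfrak M^\circ$ is obtained by regluing $T^\ast N\times\mathbb A^1$ with the translations $\kappa\lambda\,d\log g_{jk}$, for a constant $\kappa\neq0$ \cite{Fal,BH}.
\item[(M3)] Over a dense Zariski open $\mathcal A$ in the Hitchin base, the Hitchin map $h$ on the fibre $\mathfrak M_0$ is a smooth proper Lagrangian fibration. Its fibres $A$ are torsors under abelian varieties. The complement of $A^\circ=A\cap T^\ast N$ in $A$ has codimension $\geq 2$, and $A^\circ\to N$ is generically finite \cite{BNR}, \cite[Theorem II.6]{Fal}. Hence $L$ extends to a big, and thus ample, bundle on $A$.
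\item[(M4)] The monodromy of $\pi_1(\mathcal A)$ on $H^1(A,\C)$ is irreducible. Indeed, it is the group of a vanishing lattice with non-degenerate form \cite[Theorem 1.3]{Bar}.
\item[(M5)] By Narasimhan--Seshadri, $q$ identifies the irreducible unitary locus in $M_n$ with $N$. The conjugate curve gives a second fibration $\ol q:\ol M{}^\circ\to\ol N$, and the induced bijection $N\to\ol N$ is antiholomorphic. At a unitary point $\rho$, the fibres of $q$ and $\ol q$ are tangent to the two summands of the Hodge decomposition of $H^1(X,\operatorname{ad}\rho)$. Thus $(q,\ol q)$ is a local isomorphism there.
\end{enumerate}

From now on we fix admissible ranks $n_1,\dots,n_m$. The symbols $N$, $M^\circ$, $\mathcal A$, $A$ denote the products of the corresponding spaces $N_i$, $M_i^\circ$, $\mathcal A_i$, $A_i$. The symbol $\mathfrak M$ denotes the fibre product over $\mathbb A^1$, and $d=\dim N$. Then $\operatorname{Pic}(M^\circ)=\operatorname{Pic}(N)$ is freely generated by the $L_i$.

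Choose local coordinates $x$ on $N$ and affine coordinates $y$ on the fibres of $q$. Give $y_j$ degree $1$, $\partial/\partial y_j$ degree $-1$, and $x_j$, $\partial/\partial x_j$ degree $0$. The condition that a function or polyvector field be polynomial in $y$ of degree $\leq k$ does not depend on these choices. The $r$-vector fields of degree $\leq k$ form an algebraic vector bundle $\mathcal P^r_k$ on $N$.

\begin{Definition}
Let $\rho$ be a unitary point of $M^\circ$ with completed local ring $R=\C[[x,y]]$. Let $T=\bigoplus_iT_i$ be the free $R$-module of formal vector fields, decomposed according to the factors. An element of $\wedge^rT$ is \emph{$F$-finite} if its coefficients lie in $\C[[x]][y]$. We define \emph{$\ol F$-finite} in the same way using $\ol q$. A line in $\wedge^rT\otimes\Frac(R)$ is \emph{bi-finite} if it has an $F$-finite generator and an $\ol F$-finite generator.
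\end{Definition}

\section{Irreducibility of the formal tangent sheaf}
The aim of this section is to prove the following.

\begin{Theorem}\label{t:irred}
Let $\mathcal D\subseteq T\otimes\Frac(R)$ be a subspace which is spanned by $F$-finite fields and also by $\ol F$-finite fields. Then $\mathcal D=\bigoplus_{i\in I}T_i\otimes\Frac(R)$ for some $I\subseteq\{1,\dots,m\}$.
\end{Theorem}

Let $r=\dim\mathcal D$, which we may assume to be positive. The line $\wedge^r\mathcal D$ is bi-finite. We will algebraise it, show that it has a regular generator, and classify such generators.

\subsection{Algebraisation}
The first step is a formal variant of the classical fact that separately rational functions are rational. By a \emph{box} we mean an open $\mathcal B\subseteq M^\circ\cap\ol M{}^\circ$ which $(q,\ol q)$ maps isomorphically onto $U\times\ol U$, with the unitary points mapping onto the diagonal. Here $U\subseteq N$ is a coordinate ball over which both affine bundles are trivial. Every unitary point lies in a box.

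\begin{Lemma}\label{l:box}
A bi-finite line at a unitary point of a box $\mathcal B$ has a generator in $\mathcal P^r_k(U)$ for some $k$. It also has a generator of the analogous kind on $\ol U$.
\end{Lemma}
\begin{proof}
Use coordinates $(x,x')$ on $U\times\ol U$ centred at the given point. The $F$-finite generator has the form $\sum_jc_j(x)e_j$. Here $c_j\in\C[[x]]$, and the $e_j$ are the finitely many monomials in $y,\partial_x,\partial_y$ that form a basis of $\mathcal P^r_k$. The $\ol F$-finite generator has the form $\sigma'=\sum_lc'_l(x')e'_l$. All $e_j$ and $e'_l$ are holomorphic on $\mathcal B$.

The condition that $\sum_jc_je_j$ be proportional to $\sigma'$ is the vanishing of the $2\times2$ minors of their coefficients in a holomorphic frame. Expand these minors in powers of $x'$. We obtain a system of linear equations for the $c_j$ with coefficients in $\O(U)$, because each Taylor coefficient involves only finitely many coefficients of the $c'_l$. The system has a non-zero solution over $\C[[x]]$. It therefore has one over $\Frac\O(U)$, and hence over $\O(U)$. This gives the first generator. The second follows by symmetry.
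\end{proof}

\begin{Proposition}\label{p:alg}
A bi-finite line at $\rho$ is generated by an algebraic regular section of $\wedge^rT_{M^\circ}$.
\end{Proposition}
\begin{proof}
The two generators in Lemma~\ref{l:box} are proportional on all of $\mathcal B$ by the identity theorem. So they define a bi-finite line at every unitary point of $\mathcal B$, and any one of these lines determines the others. The bi-finite lines at the various unitary points thus form a covering space of $N$. Since $N$ is simply connected, our line extends to a section of this covering.

For large $k$, the sections of $\mathcal P^r_k$ lying in these lines form a non-zero meromorphic subspace of $\mathcal P^r_k$ over $N$. Indeed, on each $U$ they are cut out by linear equations with holomorphic coefficients. By (M1) the Pl\"ucker coordinates of this subspace are rational, so it contains a non-zero rational section. Hence the line comes from a saturated algebraic subsheaf $\mathcal L\subseteq\wedge^rT_{M^\circ}$ of rank one. As $M^\circ$ is smooth, $\mathcal L$ is a line bundle, say $\mathcal L\cong q^\ast\bigotimes_iL_i^{c_i}$.

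We claim that $c_i\leq0$. The inclusion of $\mathcal L$ is a section of $\wedge^rT\otimes\bigotimes_iL_i^{-c_i}$. Spread it over $\mathfrak M^\circ|_{\lambda\neq0}$ by the $\mathbb G_m$-action, using the relative tangent bundle over $\mathbb A^1$. After multiplication by a power of $\lambda$, it is regular on $\mathfrak M^\circ$ and non-zero on $T^\ast N$. Restrict it to $A^\circ$ for a general Hitchin fibre $A$. By (M3) it extends to $A$. The tangent bundle of $\mathfrak M_0$ restricts on $A$ to an extension of trivial bundles. Hence $\bigotimes_iL_i^{-c_i}$ has a non-zero section on $A=\prod_iA_i$. Since $L_i$ is ample on $A_i$, the claim follows.

In the same way we obtain $\ol{\mathcal L}\cong\ol q^\ast\bigotimes_i\ol L_i^{\,\ol c_i}$ on $\ol M{}^\circ$, with $\ol c_i\leq0$ and $\ol L_i$ ample. Near the unitary locus, $\mathcal L$ and $\ol{\mathcal L}$ are the same saturated subsheaf. On that locus we have $c_1(\ol L_i)=-c_1(L_i)$ by (M5). So $c_i=-\ol c_i$, and all $c_i$ vanish. Thus $\mathcal L$ is trivial.
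\end{proof}

\subsection{Flat coordinates near a Hitchin fibre}
Let $U\subseteq\mathcal A$ be a small ball around a point $t$ with fibre $A$. Let $\O_\lambda=\varprojlim_k\O_{\mathfrak M}/\lambda^k$, an analytic sheaf on $h^{-1}(U)$. All differentials below are relative to $\mathbb A^1$.

\begin{Proposition}\label{p:flat}
\begin{enumerate}
\item We have $H^0(h^{-1}(U),\O_\lambda)=\C[[\lambda]]$.
\item For every $\alpha\in H^1(A,\C)$ there is a multivalued section $f_\alpha$ of $\O_\lambda$ with periods $\lambda\alpha$. It is unique up to $\C[[\lambda]]$.
\item As $\alpha$ runs through a basis, the forms $df_\alpha$ give a frame of the cotangent sheaf near $A$ after inverting $\lambda$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Let $\beta$ be the Bockstein operator of $\O_\lambda/\lambda^2$ on
\[H^\bullet(h^{-1}(U),\O)=H^0(U,\wedge^\bullet R^1h_\ast\O).\]
It is a derivation of square zero. In degree zero it has the form $\varphi\mapsto\iota(d\varphi)$ for a linear map $\iota:\Omega^1_U\to R^1h_\ast\O$.

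We first show that $\iota$ is an isomorphism. This can be checked on each factor and each fibre. By (M2), the first-order deformation of $T^\ast N$ is given by the Hamiltonian vector fields of the functions $\pm\kappa\log g_{jk}$. So on $A^\circ$ the class $\beta(\varphi)$ is represented by $\pm\kappa\,\xi_\varphi(\log g_{jk})$, where $\xi_\varphi$ is the Hamiltonian vector field of $\varphi\circ h$. The map $H^1(A,\O)\to H^1(A^\circ,\O)$ is injective by (M3). Hence, up to a non-zero constant, $\iota$ is the composite
\[T_t^\ast\mathcal A\xrightarrow{\ \sim\ }H^0(A,T_A)\xrightarrow{\ c_1(L)\ }H^1(A,\O).\]
The second map is an isomorphism because $L$ is ample on $A$. It follows that the Bockstein complex is the holomorphic de Rham complex of $U$.

Let $(\mathcal C^\bullet,\delta)$ be the \v Cech complex of $\O_\lambda$ for a sufficiently fine Stein cover. It is $\lambda$-torsionfree and complete. The reduction of a $0$-cocycle is killed by $\beta$, so it is constant. Subtracting this constant, dividing by $\lambda$ and iterating proves (1).

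The reduction of a $1$-cocycle $w_0$ is killed by $\beta$. By the Poincar\'e lemma it is in the image of $\beta$. This means that $\lambda w_0=\delta f_0+\lambda^2w_1$ for a cochain $f_0$ and a cocycle $w_1$. Iterating gives $\lambda w_0=\delta(\sum_k\lambda^kf_k)$. For the constant cocycle $\alpha$ this proves (2), with uniqueness by (1). Modulo $\lambda$, the function $f_\alpha$ is the pullback of some $\varphi_\alpha\in\O(U)$, and $\iota(d\varphi_\alpha)$ is the image of $\alpha$ in $R^1h_\ast\O$.

For (3), choose classes $\alpha_1,\dots,\alpha_d$ that map to a basis of $H^1(A,\O)$, and a basis $\omega_1,\dots,\omega_d$ of $H^0(A,\Omega^1)\subseteq H^1(A,\C)$. The $\varphi_{\alpha_j}$ are coordinates near $t$. Write $\varphi_{\omega_k}=\psi_k(\varphi_{\alpha_1},\dots,\varphi_{\alpha_d})$. Then $d\psi_k$ vanishes at $t$. Set
\[g_k=\lambda^{-1}\big(f_{\omega_k}-\psi_k(f_{\alpha_1},\dots,f_{\alpha_d})\big).\]
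Modulo $\lambda$, this is a multivalued holomorphic function with periods $\omega_k-\sum_j\partial_j\psi_k\cdot\alpha_j$. Its restriction to $A$ has periods $\omega_k$, hence differential $\omega_k$. So the $df_{\alpha_j}$ and the $dg_k$ form a frame near $A$. As $df_{\omega_k}=\lambda\,dg_k+\sum_j\partial_j\psi_k\,df_{\alpha_j}$, part (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:irred}]
Let $\sigma$ be the regular generator of $\wedge^r\mathcal D$ from Proposition~\ref{p:alg}. It satisfies the Pl\"ucker relations. As in the proof of that proposition, we extend it to a non-zero relative $r$-vector field on $\mathfrak M^\circ$. Along $h^{-1}(\mathcal A)$, the complement of $\mathfrak M^\circ$ in $\mathfrak M$ has codimension $\geq2$ by (M3). So $\sigma$ extends to a neighbourhood of $h^{-1}(\mathcal A)$.

By Proposition~\ref{p:flat}.(1), the functions $\sigma(df_{\alpha_1},\dots,df_{\alpha_r})$ lie in $\C[[\lambda]]$. They define an element
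\[w\in\wedge^rH_1(A,\C((\lambda))).\]
It is non-zero by Proposition~\ref{p:flat}.(3), and it satisfies the Pl\"ucker relations. It is invariant under $\pi_1(\mathcal A)$, because the forms $df_\alpha$ are canonical. So $w$ defines an invariant subspace of dimension $r$ in $\bigoplus_iH_1(A_i,\C((\lambda)))$.

By (M4), the summands are irreducible and pairwise non-isomorphic representations of $\prod_i\pi_1(\mathcal A_i)$. Hence the subspace is the sum of the summands indexed by some $I$. For $j\notin I$ and $\alpha\in H^1(A_j,\C)$, the contraction of $\sigma$ with $df_\alpha$ therefore vanishes. By uniqueness, these $df_\alpha$ are pulled back from the $j$-th factor, and they span its cotangent sheaf after inverting $\lambda$. Thus $\sigma$ is a section of $\wedge^r(\bigoplus_{i\in I}T_i)$, first along $A$ and then on the irreducible variety $\mathfrak M^\circ$. Since $r=\sum_{i\in I}2\dim A_i$, the theorem follows.
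\end{proof}

\section{Hodge theory of the deformation ring}\label{s:hodge}
Let $K$ be a finite extension of $\Q_p$ and fix an embedding $K\subseteq\C$. Let $B$ be a smooth geometrically connected variety over $K$ with a point $b_0\in B(K)$. We assume given
\begin{itemize}
\item a non-isotrivial family $X\to B$ of smooth proper curves of genus $g$;
\item a Galois \'etale cover $Y\to X$ with group $\Phi$ and geometrically connected fibres over $B$, together with a section of $Y\to B$;
\item absolutely irreducible representations $\rho_i:\Phi\to\SL_{n_i}(K)$.
\end{itemize}
We also assume that the Zariski closure of the monodromy on the first cohomology of the complex fibres of $Y$ is connected. It is then semisimple by Deligne's theorem.

Let $\Pi$ be the fundamental group of the complex fibre $X_{b_0}$. The groups $\Gamma=\pi_1(B(\C))$ and $\pi_1^{\mathrm{\acute et}}(B)$ act on $\Pi$ and $\wh\Pi$ respectively. They fix the map to $\Phi$, and hence the point $\rho=(\rho_i)$ of $\prod_iM_{n_i}$. Let $(R,\m)$ be the completed local ring at $\rho$, over $\C$ or over $K$ according to context. Put $R_\nu=R/\m^\nu$.

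\subsection{The two realisations}
Let $\mathcal J$ be the kernel of $\Q[\Pi]\to\Q[\Phi]$ and put $Q_\nu=\Q[\Pi]/\mathcal J^\nu$. Let $\mathbb P_\nu$ be the local system on $X$ spanned by the fibrewise paths starting at the section, modulo $\mathcal J^\nu$. It is the direct image of the usual truncated path local system of $Y$.

By Beilinson's formula \cite[Proposition 3.4]{DG}, the stalks of $\mathbb P_\nu$ are given by the relative homology of algebraic pairs built from powers of the fibres of $Y$. The $\mathbb P_\nu$ and $Q_\nu$ are admissible variations of mixed Hodge structure, and composition and the diagonal are morphisms \cite{Hai,HZ}. Their $p$-adic analogues are de Rham at classical points by the de Rham comparison for pairs \cite{Bei}. Hence they are de Rham local systems \cite[Theorems 1.5 and 3.9]{LZ}.

For a $K$-linear de Rham local system $\mathbb V$ on a smooth rigid space over $K$, set
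\[D(\mathbb V)=D_\dR(\mathbb V)\otimes_{K\otimes_{\Q_p}K}K.\]
Subquotients of de Rham local systems are de Rham. The functor $D$ is a faithful exact tensor functor to filtered vector bundles with an integrable connection satisfying Griffiths transversality. It commutes with pullback and is strict for the filtrations \cite[\S\S7--8]{Sch}, \cite{LZ}. For a variation of mixed Hodge structure, we likewise write $D(\mathbb V)$ for the associated filtered flat bundle.

Suppose for a moment that $m=1$. Let $\Lambda_\nu$ be the framed deformation ring of $\rho$ modulo the $\nu$-th power of its maximal ideal. It classifies algebra maps $Q_\nu\to\operatorname{Mat}_n(\Lambda_\nu)$ lifting $\rho$ with determinant one, and the determinant condition is expressed by the diagonal of a deeper truncation. So $\Lambda_\nu$ is obtained from the $Q_\mu$ by tensor operations, kernels and cokernels. The same is true of the universal local system $\mathbb L=\mathbb P_\nu\otimes_{Q_\nu}\Lambda_\nu^n$. It is also true of $R_\nu$, which is the image in $\Lambda_\nu$ of the elements of $\Lambda_{\nu+1}$ killed by infinitesimal conjugation. For general $m$ we take tensor products.

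Thus $R_\nu$ is an algebra in complex variations of mixed Hodge structure on $B(\C)$, and an algebra in de Rham local systems on the rigid analytification of $B$. We have $\m/\m^2=\bigoplus_iH^1(\Pi,\operatorname{ad}\rho_i)^\vee$. It has Hodge types $(-1,0)$ and $(0,-1)$, each with multiplicity $d$. In particular $W_{-k}R_\nu=\m^k$.

\begin{Lemma}\label{l:realisation}
In both settings, over the formal neighbourhood of $b_0$, the algebra $D(R_\nu)$ is the truncated local ring of the relative de Rham moduli space along the flat bundle defined by $\rho$. Its connection is the isomonodromic connection, and $F^{-k}$ consists of the functions of degree $\leq k$ in $y$. In the complex setting, $\ol F$ has the same description for the conjugate curve.
\end{Lemma}
\begin{proof}
We may assume $m=1$. Put $\Lambda=D(\Lambda_\nu)$. The bundle $\mathcal E=D(\mathbb L)$ is a framed deformation over $\Lambda$ of the flat bundle of $\rho$. So it defines a map from the truncated framed de Rham deformation ring to $\Lambda$. This map is horizontal, since the connection on $\mathcal E$ extends to the total space. It is an isomorphism on cotangent spaces by the comparison theorem for $H^1$. Both rings are truncated power series rings, so it is an isomorphism. It is compatible with changes of framing, and hence identifies the unframed rings.

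Let $F'$ be the filtration by degree in $y$. We have $F^1\Lambda=0$, since this holds on the cotangent space. The reduction of $\mathcal E$ has its filtration concentrated in degree $0$. By strictness, a local basis of the reduction lifts to $F^0\mathcal E$. The resulting map $\O\otimes\Lambda^n\to\mathcal E$ is a filtered isomorphism, as one sees on the graded pieces for the maximal ideal.

In such bases the transition matrices have coefficients in $F^0\Lambda$. By transversality, the connection matrices have coefficients in $F^{-1}\Lambda$. So the underlying bundle is defined over $F^0\Lambda$, and the connection differs from one defined over $F^0\Lambda$ by a form with coefficients in $F^{-1}\Lambda$. This says that $x_j\in F^0$ and $y_j\in F^{-1}$, that is, $F'\subseteq F$.

The two filtrations have the same ranks on $\m/\m^2$, so they agree there. By strictness they agree on each $\m^j/\m^{j+1}=\operatorname{Sym}^j(\m/\m^2)$. Hence $F'=F$. The statement about $\ol F$ is the same argument applied to the conjugate curve.
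\end{proof}

\subsection{The complex monodromy}
We now work over $\C$ at the point $b_0$. Let $G_\nu$ be the Zariski closure of $\Gamma$ in $\Aut(R_\nu)$. Its action on $\m/\m^2$ has unipotent kernel, and the image is connected and semisimple. So $G_\nu$ is connected and its radical is unipotent. Let $\g_\nu$ be its Lie algebra. Then $\g=\varprojlim\g_\nu$ consists of formal vector fields vanishing at $\rho$.

By Andr\'e's theorem \cite[\S5]{And}, applied to the $Q_\mu$, the connected monodromy group is normalised by the Mumford--Tate group. Hence $\g_\nu$ is a mixed Hodge substructure of $\Der(R_\nu)$. Let $I^{a,b}$ be Deligne's bigrading, which splits $F$ and $W$. Let $J^{a,b}$ be the conjugate bigrading, which splits $\ol F$ and $W$. Both are compatible with morphisms and tensor products, and
\[I^{a,b}\equiv J^{a,b}\mod\sum_{a'<a,\ b'<b}I^{a',b'}.\]
Each $I^{a,b}(\g)$ is finite-dimensional. For $k\geq 1$ we obtain a closed subalgebra
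\[\uu_k=\prod_{a<0,\ a+b\leq-k}I^{a,b}(\g)=\prod_{a<0,\ a+b\leq-k}J^{a,b}(\g).\]
By Lemma~\ref{l:realisation}, the elements of any $F^a\g$ are $F$-finite, and those of any $\ol F{}^b\g$ are $\ol F$-finite. All $R$-submodules of $T$ are closed. So Theorem~\ref{t:irred} applies to the span of $\uu_k$ and to the span of $[\uu_k,\uu_k]$.

\begin{Proposition}\label{p:transitive}
For every $k$, the brackets $[\uu_k,\uu_k]$ span $T\otimes\Frac(R)$.
\end{Proposition}
\begin{proof}
By Theorem~\ref{t:irred}, it suffices to see that the brackets have non-zero image in each factor. The projection of $\g$ onto the monodromy algebra of a factor is a surjective morphism of mixed Hodge structures. So we may assume $m=1$.

We have $\g\neq0$. Otherwise $\Gamma$ would act trivially on $R$, and hence on the irreducible variety $M_n$. It would then fix the $(n-1)$-st symmetric power of a Fuchsian representation, and thus a point of Teichm\"uller space. Its image in the mapping class group would be finite. By the theorem of the fixed part and Torelli's theorem, the family would be isotrivial.

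Suppose that $\uu_k=0$. As $\g/W_{-k}\g$ is finite-dimensional, we get $\g=F^a\g$ for some $a$. A non-zero element of some $J^{a',b'}(\g)$ is then both $F$-finite and $\ol F$-finite. The line that it spans contradicts Theorem~\ref{t:irred}. So all $\uu_k$ are non-zero. They decrease and have zero intersection, so they are infinite-dimensional.

By Theorem~\ref{t:irred}, $\uu_k$ contains a basis $\xi_1,\dots,\xi_{2d}$ of $T\otimes\Frac(R)$. Suppose that $\uu_k$ is abelian. Then every element $\sum_jf_j\xi_j$ of $\uu_k$ satisfies $\xi_l(f_j)=0$ for all $j$ and $l$. So the $f_j$ are constant and $\uu_k$ is finite-dimensional, a contradiction.
\end{proof}

\section{The $p$-adic monodromy}\label{s:padic}
We keep the setting of \S\ref{s:hodge}. Let $S$ be a closed disc over $K$ with coordinate $z$. Let $S\to B^{\mathrm{an}}$ be a morphism with Zariski dense image that sends $0$ to $b_0$. Then $\O_{B,b_0}\to K[[z]]$ is injective. By linear disjointness, the formal curve $\operatorname{Spec}\C[[z]]\to B_\C$ is Zariski dense as well.

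Let $\h_\nu$ be the Lie algebra of the Zariski closure of $\pi_1(S_C)$ in $\Aut(R_\nu)$ over $K$. It is normalised by $\pi_1(S)$, so it is a de Rham local subsystem of $\Der(R_\nu)$ on $S$. Let $\h'_\nu$ be the fibre of $D(\h_\nu)$ at $0$. It becomes conjugate to $\h_\nu$ over $B_\dR$. It is therefore the Lie algebra of a connected algebraic group $H'_\nu$ of automorphisms of the fibre of $D(R_\nu)$.

Trivialise $D(R_\nu)$ over $K[[z]]$ by horizontal sections, and write $F(z)$ for its Hodge filtration. By Lemma~\ref{l:realisation}, extension of scalars to $\C$ identifies the fibre at $0$ with the complex ring $R_\nu$. It identifies $F(z)$ with the complex period map along the formal curve. We may thus compare $\h'_\nu$ and $\g_\nu$ inside $\Der(R_\nu)$.

\subsection{The Kodaira--Spencer field}
\begin{Lemma}\label{l:KS}
There is $\gamma(z)\in H'_\nu(K[[z]])$ with $F(z)=\gamma(z)F(0)$.
\end{Lemma}
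\begin{proof}
Let $H$ be the Zariski closure of $\pi_1(S)$ in $\Aut(R_\nu)$, and let $H^{\mathrm{geo}}$ be the normal subgroup given by $\pi_1(S_C)$. Every representation $\mathbb V$ of $H$ is a de Rham local system on $S$. The Kodaira--Spencer field $\theta=\gr\nabla_{\partial_z}$ is a linear endomorphism of degree $-1$ of $\gr D(\mathbb V)$. It is functorial in $\mathbb V$ and satisfies the Leibniz rule for tensor products. By Tannaka duality it is a section of $\gr^{-1}D(\operatorname{Lie}H)$.

A representation of $H/H^{\mathrm{geo}}$ is pulled back from $\operatorname{Spa}(K)$, so $\theta$ vanishes on it. Hence $\theta$ lies in $\gr^{-1}D(\h_\nu)$. Lift it to a section $\xi(z)$ of $F^{-1}D(\h_\nu)$. In our trivialisation $\xi(z)\in\h'_\nu[[z]]$, and $\partial_z-\xi(z)$ preserves $F(z)$. Let $\gamma\in H'_\nu(K[[z]])$ be the solution of $\partial_z\gamma=\xi\gamma$ with $\gamma(0)=1$. Then $\partial_z$ preserves $\gamma^{-1}F(z)$, so this filtration is constant.
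\end{proof}

\subsection{Ax--Schanuel}
A connected complex algebraic group is \emph{sparse} if no proper analytic subgroup is Zariski dense. We use the following consequence of \cite[Theorem A]{BCFN}.

\begin{Theorem}[Bl\'azquez-Sanz--Casale--Freitag--Nagloo]\label{t:AS}
Let $P\to B_\C$ be a principal $G$-bundle with a flat connection whose Galois group is $G$, and assume that $G$ is sparse. Let $\mathcal V$ be an irreducible analytic subvariety of a horizontal leaf whose projection to $B_\C$ is Zariski dense. Then the Zariski closure of $\mathcal V$ has dimension at least $\dim\mathcal V+\dim G$.
\end{Theorem}

Recall Chevalley's theorem that a linear Lie algebra and its algebraic hull have the same derived algebra. It shows that $G_\nu$ is sparse. Indeed, a Zariski dense subalgebra of $\g_\nu$ contains $[\g_\nu,\g_\nu]$. The abelianisation of $G_\nu$ is a vector group, so the subalgebra is algebraic, and hence equal to $\g_\nu$.

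\begin{Lemma}\label{l:codim}
The subspace $\g_\nu\cap(\h'_\nu+F^0\End(R_\nu))$ has codimension less than $\dim B$ in $\g_\nu$.
\end{Lemma}
\begin{proof}
Let $P\to B_\C$ be the $G_\nu$-bundle of frames of the local system $R_\nu$, with the algebraic structure for which the connection is regular singular. Its Galois group is $G_\nu$. By admissibility the Hodge filtration is algebraic. Pulling it back along a frame therefore gives a morphism $\phi$ from $P$ to a flag variety of $R_\nu$. Let $Z$ be the closure of the orbit $H'_\nu F(0)$. It is smooth at $F(0)$, with tangent space $(\h'_\nu+F^0\End)/F^0\End$.

Let $\epsilon$ be the identity frame over $b_0$. By Lemma~\ref{l:KS}, the horizontal lift of the formal curve through $\epsilon$ lies in $\phi^{-1}(Z)$. So it lies in an irreducible component $\mathcal V$ of the analytic germ at $\epsilon$ of the intersection of $\phi^{-1}(Z)$ with the leaf. The projection of $\mathcal V$ is Zariski dense. By Theorem~\ref{t:AS}, the Zariski closure of $\mathcal V$ has dimension greater than $\dim G_\nu$.

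The fibre of this closure over $b_0$ thus has dimension greater than $\dim G_\nu-\dim B$ at $\epsilon$. It is contained in $\{\gamma\in G_\nu:\gamma^{-1}F(0)\in Z\}$. Taking tangent spaces gives the result.
\end{proof}

The point of Lemma~\ref{l:codim} is that the bound does not depend on $\nu$.

\begin{Proposition}\label{p:det}
For some $\nu$, there are $\eta_1,\dots,\eta_{2d}\in[\h_\nu,\h_\nu]$ and $u_1,\dots,u_{2d}\in R_\nu$ such that $\det(\eta_j(u_l))\neq0$ in $R_\nu$.
\end{Proposition}
\begin{proof}
The assertion says that the determinant map
\[\wedge^{2d}[\h_\nu,\h_\nu]\otimes\wedge^{2d}R_\nu\to R_\nu\]
is non-zero. This is a morphism of de Rham local systems. So it suffices to prove the assertion for $\h'_\nu$ over $\C$.

An element of $\g_\nu\cap(\h'_\nu+F^0\End)$ differs from an element of $\h'_\nu$ by a derivation in $F^0$. Hence the preimages in $\g$ of these subspaces decrease with $\nu$. They are open and of bounded codimension, so they stabilise, and they all contain $W_{-k}\g$ for some $k$. Consequently, for every $\nu$ and every $\xi\in I^{a,b}(\g)$ with $a<0$ and $a+b\leq-k$, there is $\tilde\xi\in\h'_\nu$ such that
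\begin{equation}\label{eq:approx}
\tilde\xi-\xi\in F^0\Der(R_\nu)\subseteq F^{a+1}\Der(R_\nu).
\end{equation}

By Proposition~\ref{p:transitive}, there are $I$-homogeneous $\xi_j,\xi'_j\in\uu_k$ such that the brackets $[\xi_j,\xi'_j]$, for $j=1,\dots,2d$, are linearly independent over $R$. Choose $I$-homogeneous generators $u_1,\dots,u_{2d}$ of $\m$. Then $\det([\xi_j,\xi'_j](u_l))$ is a non-zero element of some $I^{a_0,b'}(R)$. Choose $\nu$ such that it is non-zero in $R_\nu$, and put $\eta_j=[\tilde\xi_j,\tilde\xi'_j]$. By \eqref{eq:approx}, the element $\det(\eta_j(u_l))$ has the same image as the previous determinant in $\gr_F^{a_0}R_\nu$. This image is non-zero.
\end{proof}

\subsection{Open orbits}
\begin{proof}[Proof of Theorem~\ref{t:main}]
We are free to enlarge $K$. We may also replace $S$ by a space mapping to it over which the family stays non-isotrivial, since an orbit is open as soon as it contains an open orbit of a subgroup. So we may assume that $S$ is a closed disc and that $K$ contains the Galois closure of $E$.

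We first reduce to the setting above. Let $\Phi$ be a finite quotient of $\wh\Pi$ through which all $\rho_i$ factor. After shrinking $S$, the family has a level structure and a corresponding pointed $\Phi$-cover $Y$. This gives a morphism from $S$ to the analytification of the quasi-projective moduli scheme of such data. Let $B$ be the smooth locus of the Zariski closure of its image, and shrink $S$ around a $K$-point that maps into $B$. Finally, pass to a finite \'etale cover of $B$ on which the algebraic monodromy group of $H^1(Y)$ is connected. After enlarging $K$ and shrinking once more, $S$ lifts to this cover.

We regard $\prod_i\mathcal M_{n_i}(E)$ as a $\Q_p$-analytic manifold of dimension $e$. It is open in the $\Q_p$-points of the Weil restriction of $\prod_iM_{n_i}$. After extension of scalars to $K$, the completed local ring of the Weil restriction at $(\rho_i)$ is the ring $R$ attached to the tuple $(\tau\rho_i)_{i,\tau}$, where $\tau$ runs through the embeddings $E\to K$. We apply Proposition~\ref{p:det} to this tuple, for which $2d=e$.

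Next we construct $V$. On each factor, the traces of suitable elements $w_j\in\Pi$ give local coordinates at $\rho_i$. On a small ball there is a universal family $\rho_u:\Pi\to\SL_{n_i}(\O_E\langle u\rangle)$ congruent to $\rho_i$ modulo $p$, with coordinates
\[u_j=p^{-k}(\operatorname{tr}\rho_u(w_j)-\operatorname{tr}\rho_i(w_j)).\]
Since $\Pi$ is finitely generated, $\rho_u$ has finite image modulo each power of $p$. It therefore extends continuously to $\wh\Pi$, and $\operatorname{tr}\rho_u(\gamma w)\in\O_E\langle u\rangle$ depends continuously on $\gamma\in\pi_1(S_C)$ for each $w\in\Pi$. Let $V\cong\Z_p^e$ be the product of these balls, with $\Z_p$-coordinates $u_1,\dots,u_e$. Then an open subgroup $\mathcal G\subseteq\pi_1(S_C)$ preserves $V$ and acts continuously on $\Z_p\langle u\rangle$ by automorphisms congruent to the identity modulo $p^2$.

In the situation of part (2), each residual representation $\ol\rho_i$ is absolutely irreducible, and the obstruction group $H^2(\Pi,\operatorname{ad}\ol\rho_i)$ vanishes by duality. The deformation ring is thus a power series ring over $\O_E$, in variables $t_j$ vanishing at $\rho_i$. The group $\pi_1(S_C)$ acts continuously on it. Using the coordinates $t_j/\varpi$ for a uniformiser $\varpi$ of $E$, we get the same conclusion for the entire residue disc.

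For $\gamma\in\mathcal G$, the series $\log\gamma$ converges to a derivation of $\Z_p\langle u\rangle$. The map $(t,v)\mapsto\gamma^tv$ is analytic on $\Z_p\times V$, with $t$-derivative $\log\gamma$ at $t=0$ \cite{Poo}. The image of $\mathcal G$ in $\Aut(R_\nu)$ is a compact $p$-adic Lie group, and its Lie algebra is spanned by the $\log\gamma$. The $K$-span of this Lie algebra has algebraic hull $\h_\nu$, so it contains $[\h_\nu,\h_\nu]$ by Chevalley's theorem.

By Proposition~\ref{p:det} and multilinearity, there are $\gamma_1,\dots,\gamma_e\in\mathcal G$ such that $\log\gamma_1\wedge\dots\wedge\log\gamma_e\neq0$. That is,
\[\Delta=\det\big((\log\gamma_j)(u_l)\big)\in\Z_p\langle u\rangle\]
is non-zero. If $\Delta(v)\neq0$, the map
\[\Z_p^e\to V,\qquad (t_1,\dots,t_e)\mapsto\gamma_1^{t_1}\cdots\gamma_e^{t_e}v\]
has invertible derivative at $0$. By the inverse function theorem, the orbit of $v$ contains a neighbourhood of $v$. Hence it is open.
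\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:complex}]
The family is defined over a finitely generated field. Embed this field into a finite extension $K$ of $\Q_p$, and let $S$ be the analytification of the base. The outer action of $\pi_1(S_C)$ on $\wh\Pi$ factors through the profinite completion of the topological fundamental group of the base. The orbits of this completion are the closures of the $\Gamma$-orbits. So the first statement follows from Theorem~\ref{t:main}. For the second, $\prod_iM_{n_i}$ is geometrically irreducible, so a non-empty open set of smooth $E$-points is Zariski dense in it.
\end{proof}

\end{document}
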